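\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\title[Complete families of curves of given gonality]{A uniform bound for complete families of curves of given gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\begin{document}

\begin{abstract}
We prove that a complete subvariety of the moduli space of smooth curves of genus $g\ge 2$ whose general member has gonality $d$ has dimension at most $2d-4$, independently of $g$, in characteristic $0$ or greater than $d$. Thus Diaz's bound $g-2$ drops on every special gonality locus by the codimension of that locus. The proof uses Chern classes of principal parts along the branch divisor and an induction on base points. More generally, we show that the largest dimension of a complete family of pencils of degree $d$ with a marked member supported on at most $a$ points is $d+a-3$.
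\end{abstract}
\maketitle

\section{Introduction}

In 1967 Kodaira \cite{Kod67} constructed non-isotrivial families of smooth projective curves over a complete base. Since then it has been an open problem to determine how large a complete subvariety $Z$ of the moduli space $M_g$ can be, see \cite[Section 2.D]{HM98}. Iterating Kodaira's construction gives examples whose dimension has order $\log g$. In the other direction, Diaz \cite{Dia84} proved in 1984 that
\[\dim Z\le g-2\]
in characteristic $0$, and Looijenga \cite{Loo95} extended this to every characteristic. One expects better bounds when the curves in $Z$ carry rational functions of small degree. We recall what is known.

\subsection*{Functions with a single pole}
The curves which admit a non-constant function of degree at most $d\le g$ with a single pole form a locus of dimension $2g+d-3$, introduced by Arbarello \cite{Arb74}. The method of Diaz and Looijenga bounds the dimension of its complete subvarieties by $d-2$. It depends on the totally ramified fiber at infinity, which partly rigidifies the target line.

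\subsection*{Gonality}
For $2\le d\le g/2+1$ the curves of gonality at most $d$ form a locus of dimension $2g+2d-5$. A family of such curves need not have a totally ramified fiber. Moreover, its target lines may form a non-trivial $\mathbb{P}^1$-bundle, and its pencils may acquire base points. It is natural to ask whether the dimension of a complete subvariety of this locus is nevertheless bounded in terms of $d$ alone.

\subsection*{Low degrees}
For $d=2$ the answer is classical, since the hyperelliptic locus is affine. Following work of Patel and Vakil \cite{PV15}, Canning and Larson \cite[Theorem 1.1]{CL22} computed the rational Chow ring of the Hurwitz space of smooth triple covers of the line. The ample class $\kappa_1$ satisfies $\kappa_1^3=0$ there, which excludes complete threefolds. They also obtained relations in degrees $4$ and $5$. Their method rests on structure theorems for covers which are available only for $d\le 5$. To our knowledge, no bound independent of $g$ has been stated for any $d\ge 4$.

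\medskip
We answer the question for all $d$. Varieties are always reduced and irreducible. A property holds for the general curve in $Z$ if it holds on a dense open subset of $Z$. We write $G^1_d(X)$ for the scheme of pencils of degree $d$ on a curve $X$, with base points allowed.

\begin{Thm}\label{mainthm}
Let $g\ge 2$ and $d\ge 2$ be integers and let $k$ be an algebraically closed field of characteristic $0$ or greater than $d$. Let $Z\subseteq M_g$ be a complete subvariety over $k$. If the general curve in $Z$ has gonality $d$, then
\[\dim Z\le 2d-4.\]

More generally, if the general curve $X$ in $Z$ satisfies $\dim G^1_d(X)\ge\rho$ for some $\rho\ge 0$, then $\dim Z\le 2d-4-\rho$. If the general curve in $Z$ has a rational function of degree $d$ with at most $a$ distinct poles, then $\dim Z\le d+a-3$.
\end{Thm}

For $d\le g/2+1$ the locus of gonality at most $d$ has codimension $g+2-2d$, and
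\[2d-4=(g-2)-(g+2-2d).\]
Hence Theorem \ref{mainthm} improves Diaz's bound whenever the curves in $Z$ do not have the generic gonality. For curves of generic gonality it gives a new proof of Diaz's bound, but no improvement. Other special linear series can be treated by passing to pencils.

\begin{Cor}\label{cor}
Let $Z\subseteq M_g$ be a complete subvariety over $\mathbb{C}$, where $g\ge 2$.
\begin{enumerate}
\item[(i)] If $g\ge 4$ and the general curve in $Z$ has Clifford index $c$, then $\dim Z\le 2c+1$.
\item[(ii)] If the general curve in $Z$ has a linear series of degree $\delta$ and dimension $r$ with $1\le r\le g+1$, then $\dim Z\le 2\delta-3r-1$.
\item[(iii)] We have $\dim Z\le g-2$. If equality holds, then for every $d$ and for the general curve $X$ in $Z$, the scheme $G^1_d(X)$ is empty or has dimension at most $2d-2-g$.
\end{enumerate}
\end{Cor}

Theorem \ref{mainthm} is a consequence of a sharp result on families of pencils. A \emph{marked pencil} on a curve is a pencil $\Lambda$ of effective divisors together with a member $E\in\Lambda$. Families of marked pencils are defined in Section \ref{sec_pencils}.

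\begin{Thm}\label{thm_pencils}
Let $g$, $d$ and $k$ be as in Theorem \ref{mainthm} and let $1\le a\le d$. Consider a family of marked pencils of degree $d$ on smooth curves of genus $g$ over a projective variety $B$. Assume that every marked member is supported on at most $a$ points, and that every isomorphism class of marked pencils occurs on a subset of $B$ of dimension at most $e$. Then
\[\dim B\le d+a-3+e.\]
For every $d$ and $a$, equality is attained by a family with $g=2$ and $e=0$.
\end{Thm}

The examples for equality vary the pencil on a fixed curve. We do not know whether the bound $2d-4$ in Theorem \ref{mainthm} is attained for any $d\ge 3$.

Let us describe the proof. If no pencil has a base point, the branch divisors form a family of divisors of degree $n=2g-2+2d$ on a $\mathbb{P}^1$-bundle over $B$. Since the curves are smooth, all multiplicities in these divisors are at most $d-1$. Hence a bundle of principal parts has a nowhere vanishing section, and its top Chern class gives the relation
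\[\prod_{j=0}^{d-1}\bigl(u+(n-2j)\sigma\bigr)=0.\]
Here $u$ is pulled back from an ample class on the moduli space of binary forms and $2\sigma$ is the relative tangent class. The genus enters the coefficients of this relation, but not its degree. Eliminating $\sigma$, we find $u^{2d-3}=0$. If some pencil has a base point, then base points occur in codimension at most one. Removing one lowers $d$ by $1$ and forgets at most one further parameter, which is exactly what the induction allows.

Relations of this kind are standard in the equivariant cohomology of binary forms, see Feh\'er, N\'emethi and Rim\'anyi \cite{FNR06}. Principal parts are also the source of the relations in \cite{CL22}, where they are applied to the equations of the curve. Applying them to the branch divisor removes the need for a structure theorem. The use of branch points to control complete families goes back to Diaz \cite{Dia84}.

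\subsection*{Outline}
In Section \ref{sec_forms} we bound complete families of divisors on the line with bounded multiplicities. Section \ref{sec_pencils} contains the facts on marked pencils that we need. We treat pencils without base points in Section \ref{sec_branch}. The two theorems are proved in Section \ref{sec_proof} and the corollary in Section \ref{sec_cor}.

\section{Divisors on the projective line}\label{sec_forms}

In this section $k$ is any algebraically closed field. Let $B$ be a projective variety, $W$ a vector bundle of rank $2$ on $B$ and
\[p\colon P=\operatorname{Proj}\operatorname{Sym}W\to B\]
the associated $\mathbb{P}^1$-bundle. Let $D\subseteq P$ be a relative effective Cartier divisor of degree $n$. We fix an integer $m\ge 1$ with $n>2m$ and assume that every point of every fiber $D_b$ has multiplicity at most $m$.

We first recall the classifying morphism. Write $\mathcal{O}_P(D)\cong\mathcal{O}_P(n)\otimes p^*N$ with a line bundle $N$ on $B$. Then $D$ is defined by a nowhere vanishing section of $\operatorname{Sym}^nW\otimes N$. Evaluating a homogeneous $\operatorname{SL}_2$-invariant of even degree $q$ on it gives a section of
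\[N^{\otimes q}\otimes(\det W)^{\otimes nq/2}.\]
A binary form of degree $n$ is stable if all its roots have multiplicity less than $n/2$, and the invariant-theoretic quotient is a geometric quotient on the stable locus \cite[Theorem 1.10 and Section 4.1]{MFK94}. So for sufficiently divisible $q$ these sections define a morphism
\[\Phi\colon B\to\mathbb{P}^{\nu},\]
and $\Phi(b)=\Phi(b')$ holds if and only if there is an isomorphism $P_b\cong P_{b'}$ taking $D_b$ to $D_{b'}$.

The following proposition is the aim of this section.

\begin{Pro}\label{pro_forms}
Let $1\le l\le m$ and assume in addition that every $D_b$ has a point of multiplicity at least $l$. Then
\[\dim\Phi(B)\le 2m-l-1.\]
\end{Pro}

For $l=1$ the additional assumption is empty. We regard Chern classes as operators on Chow groups with rational coefficients \cite[Chapter 3]{Ful98}, and we set
\[u=c_1(N)+\tfrac n2c_1(W),\qquad \sigma=c_1(\mathcal{O}_P(1))-\tfrac12p^*c_1(W).\]
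As $\omega_{P/B}\cong\mathcal{O}_P(-2)\otimes p^*\det W$, we have
\begin{align}\label{equ_classes}
c_1(\Phi^*\mathcal{O}(1))=qu,\qquad c_1\bigl(\mathcal{O}_P(D)\otimes\omega_{P/B}^{\otimes j}\bigr)=p^*u+(n-2j)\sigma.
\end{align}
The projective bundle relation reads
\begin{align}\label{equ_square}
\sigma^2=p^*w,\qquad\text{where } w=\tfrac14c_1(W)^2-c_2(W).
\end{align}
We define homogeneous polynomials in $\mathbb{Q}[U,S]$ by
\begin{align*}
F(U,S)&=\prod_{j=0}^m\bigl(U+(n-2j)S\bigr),\qquad
G(U,S)=\prod_{j=l}^m\bigl(U+(n-2j)S\bigr),\\
C(U,S)&=\frac{F(U,S)-F(U,-S)}{2S}.
\end{align*}
The proposition will follow from two lemmas. The first one provides two relations on $B$.

\begin{Lem}\label{lem_relations}
Let $s\colon B\to P$ be a section such that $s(b)$ has multiplicity at least $l$ in $D_b$ for all $b$. Put $\alpha=s^*\sigma$. Then
\[C(u,\alpha)\cap[B]=0\qquad\text{and}\qquad G(u,\alpha)\cap[B]=0.\]
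\end{Lem}
\begin{proof}
Let $J^i$ be the bundle of relative principal parts of order $i$ of $\mathcal{O}_P(D)$. It has a filtration with graded pieces $\mathcal{O}_P(D)\otimes\omega_{P/B}^{\otimes j}$ for $0\le j\le i$. The equation of $D$ induces a section $\tau_i$ of $J^i$, which vanishes at $y\in P_b$ if and only if $y$ has multiplicity greater than $i$ in $D_b$.

In particular, $\tau_m$ vanishes nowhere. Hence the top Chern class of $J^m$ is zero, and (\ref{equ_classes}) gives
\[F(p^*u,\sigma)\cap[P]=0.\]
Write $F=A+SC$, where both $A$ and $C$ are even in $S$. Pulling back (\ref{equ_square}) by $s$ gives $w=\alpha^2$, so that $\sigma^2=p^*\alpha^2$. Therefore
\[F(p^*u,\sigma)=p^*A(u,\alpha)+\sigma\cdot p^*C(u,\alpha).\]
We have $p_*[P]=0$ and $p_*(\sigma\cap[P])=[B]$. The first relation now follows from the projection formula.

The section $s^*\tau_{l-1}$ vanishes at every point of $B$. As $B$ is reduced, it is zero. Thus $s^*\tau_m$ is a nowhere vanishing section of the kernel of $s^*J^m\to s^*J^{l-1}$. By (\ref{equ_classes}) the top Chern class of this kernel is $G(u,\alpha)$, which proves the second relation.
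\end{proof}

The second lemma eliminates $\alpha$.

\begin{Lem}\label{lem_elimination}
The monomial $U^{2m-l}$ lies in the ideal $(C,G)\subseteq\mathbb{Q}[U,S]$.
\end{Lem}
\begin{proof}
The zeros of $G$ in $\mathbb{P}^1$ are the points $(2j-n:1)$ for $l\le j\le m$. For these $j$ we have $F(2j-n,1)=0$, and hence
\[2C(2j-n,1)=-F(2j-n,-1)=-\prod_{i=0}^m(2i+2j-2n).\]
This is non-zero, because $i+j\le 2m<n$. So $C$ and $G$ are coprime forms of degrees $m$ and $m-l+1$. Writing $R_i$ for the space of forms of degree $i$, we conclude that the linear map
\[R_{m-l}\oplus R_{m-1}\to R_{2m-l},\qquad (Q_1,Q_2)\mapsto Q_1C+Q_2G\]
is injective. Both sides have dimension $2m-l+1$, so it is also surjective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_forms}]
The points of multiplicity at least $l$ in the fibers of $D$ form a closed subset of $P$, namely the zero set of $\tau_{l-1}$. It is finite and surjective over $B$. We replace $B$ by a reduced irreducible component of this set which maps onto $B$. This does not change $\Phi(B)$, and it provides a section $s$ as in Lemma \ref{lem_relations}. The two lemmas now give
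\[u^{2m-l}\cap[B]=0.\]
On the other hand, let $r=\dim\Phi(B)$ and let $H$ be an ample class on $B$. The preimage of $r$ general hyperplanes under $\Phi$ is non-empty of codimension $r$, so $\deg(H^{\dim B-r}u^r\cap[B])>0$ by (\ref{equ_classes}). It follows that $r<2m-l$.
\end{proof}

Although we will not use it, we note that the proposition is sharp for all $l$, $m$ and $n$. Fix distinct $t_1,\dots,t_n\in k$. Let $B^\circ$ be the variety of planes $\langle v_0,v_1\rangle\subseteq k[t]$ spanned by coprime polynomials of degree $m$ with $v_0(t_1)=\dots=v_0(t_l)=0$. Its dimension is $2m-l-1$. Evaluation at the points $t_i$ defines $n$ sections of the tautological $\mathbb{P}^1$-bundle over $B^\circ$. Let $B$ be the closure of their graph in the $n$-fold fiber product of this bundle over the Grassmannian, and let $D$ be the sum of the resulting $n$ sections over $B$.

The first $l$ sections coincide. No $m+1$ of them meet, since otherwise a non-zero polynomial of degree at most $m$ would vanish at $m+1$ of the points $t_i$. Finally, a rational function of degree $m$ is determined by its values at $n>2m$ points. Hence $\Phi$ has finite fibers on $B^\circ$, and $\dim\Phi(B)=2m-l-1$.

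\section{Marked pencils}\label{sec_pencils}

In this section we set up families of marked pencils and their parameter spaces. All curves are smooth, projective and connected of genus $g\ge 2$. We refer to \cite[Chapter XXI, Section 3]{ACG11} for linear series in families.

A \emph{family of marked pencils} of degree $d$ over a scheme $B$ consists of
\begin{itemize}
\item a smooth projective family of curves $\pi\colon\mathcal{X}\to B$,
\item a line bundle $L$ on $\mathcal{X}$ of relative degree $d$,
\item a vector bundle $W$ of rank $2$ on $B$ and a homomorphism $\pi^*W\to L$, such that $W_b\to H^0(\mathcal{X}_b,L_b)$ is injective for all $b\in B$, and
\item a line subbundle $M\subseteq W$.
\end{itemize}
We write $\Lambda_b$ for the pencil defined by $W_b$ and $E_b$ for its member defined by $M_b$. An isomorphism of marked pencils is an isomorphism of the curves which respects the pencils and the marked members.

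For every $a$, the set of points $b$ such that $E_b$ is supported on at most $a$ points is closed. Indeed, the divisors with this property form a closed subset of the relative symmetric product $\operatorname{Sym}^d(\mathcal{X}/B)$. It is the union of the images of the finitely many proper maps $(x_1,\dots,x_a)\mapsto\sum\mu_ix_i$ with $\mu_i\ge 0$ and $\sum\mu_i=d$.

Let us recall the parameter space of marked pencils on a family of curves $\mathcal{X}\to S$ with a section $o$. There is a Poincar\'e bundle $\mathcal{L}$ on $\mathcal{X}\times_S\operatorname{Pic}^d(\mathcal{X}/S)$. Put $\Sigma=2g\cdot o$ and let $\operatorname{pr}$ be the second projection. The sheaves
\[K^0=\operatorname{pr}_*\mathcal{L}(\Sigma)\qquad\text{and}\qquad K^1=\operatorname{pr}_*\bigl(\mathcal{L}(\Sigma)|_\Sigma\bigr)\]
are locally free and commute with base change. After any base change, the kernel of $K^0\to K^1$ is the direct image of $\mathcal{L}$. In the bundle of flags $M\subseteq W\subseteq K^0$ of ranks $1$ and $2$, let $\mathcal{P}_d(\mathcal{X}/S)$ be the zero scheme of $W\to K^1$. It is projective over $S$ and carries a family of marked pencils. Its points over $s\in S$ correspond bijectively to the marked pencils of degree $d$ on $\mathcal{X}_s$. Every family of marked pencils on a base change of $\mathcal{X}$ has a classifying morphism to it. For a single curve $X$ we write $\mathcal{P}_d(X)$. This is a $\mathbb{P}^1$-bundle over $G^1_d(X)$.

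We say that a family of marked pencils over $B$ has \emph{redundancy at most $e$} if every isomorphism class occurs on a subset of $B$ of dimension at most $e$. These subsets are closed by the following lemma.

\begin{Lem}\label{lem_redundancy}
Consider a family of marked pencils of degree $d$ over a variety $B$. Let $X$ be a curve and $T\subseteq\mathcal{P}_d(X)$ a closed subset. Then the set $B_T$ of points $b\in B$ whose marked pencil is isomorphic to a member of $T$ is closed. If the family has redundancy at most $e$, then
\[\dim B_T\le e+\dim T.\]
\end{Lem}
\begin{proof}
The scheme $I=\operatorname{Isom}_B(X\times B,\mathcal{X})$ is finite over $B$ by \cite[Theorem 1.11]{DM69}. Over $I$ we obtain a family of marked pencils on the fixed curve $X$, and hence a morphism $\gamma\colon I\to\mathcal{P}_d(X)$. The set $B_T$ is the image of $\gamma^{-1}(T)$, so it is closed. Every fiber of $\gamma$ maps finitely to the subset of $B$ belonging to one isomorphism class. Thus the fibers of $\gamma$ have dimension at most $e$, and $\dim\gamma^{-1}(T)\le e+\dim T$.
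\end{proof}

\section{An application to the branch divisor}\label{sec_branch}

From now on the characteristic of $k$ is $0$ or greater than $d$. In this section we prove Theorem \ref{thm_pencils} for pencils without base points. For the induction it is convenient to allow $a>d$.

\begin{Pro}\label{pro_free}
Let $a\ge 1$. Consider a family of marked pencils of degree $d\ge 2$ and redundancy at most $e$ over a projective variety $B$. If no $\Lambda_b$ has a base point and every $E_b$ is supported on at most $a$ points, then
\[\dim B\le d+a-3+e.\]
\end{Pro}
\begin{proof}
The surjection $\pi^*W\to L$ defines a $B$-morphism
\[f\colon\mathcal{X}\to P=\operatorname{Proj}\operatorname{Sym}W.\]
It is finite and flat of degree $d$, since it is proper and has these properties on each fiber. By our assumption on the characteristic, every $f_b$ is separable and tamely ramified.

The differential of $f$ is a section of $\omega_{\mathcal{X}/B}\otimes f^*\omega_{P/B}^{-1}$. Let $D\subseteq P$ be the zero scheme of its norm. As the norm commutes with base change, $D$ is a relative effective Cartier divisor and $D_b$ is the branch divisor of $f_b$. Its degree is $n=2g-2+2d$, and
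\[\operatorname{mult}_yD_b=d-\#f_b^{-1}(y)\le d-1\]
for all $y\in P_b$. We put $m=d-1$ and $l=\max(d-a,1)$. Then $n>2m$ and $1\le l\le m$. Since $D_b\neq 0$ and $E_b$ is a fiber of $f_b$, every $D_b$ has a point of multiplicity at least $l$. Proposition \ref{pro_forms} yields
\begin{align}\label{equ_image}
\dim\Phi(B)\le\begin{cases}d+a-3&\text{if }a<d,\\ 2d-4&\text{if }a\ge d.\end{cases}
\end{align}

It remains to bound the fibers of $\Phi$. Up to isomorphism, there are only finitely many covers of $\mathbb{P}^1$ of degree $d$ with a given branch divisor. This holds because the tame fundamental group of the complement of finitely many points is topologically finitely generated \cite[Expos\'e XIII, Corollaire 2.12]{SGA1}. So on a given fiber of $\Phi$ the pairs $(\mathcal{X}_b,\Lambda_b)$ belong to finitely many isomorphism classes $(X_i,\Lambda_i)$.

Let $T_i\subseteq\mathcal{P}_d(X_i)$ be the closed set of marked pencils $(\Lambda_i,E)$ such that $E$ is supported on at most $a$ points. If $a<d$, then $E$ must be a ramified fiber, and $T_i$ is finite. If $a\ge d$, then $T_i$ is a curve. By Lemma \ref{lem_redundancy} the fibers of $\Phi$ have dimension at most $e$ in the first case and at most $e+1$ in the second case. Together with (\ref{equ_image}) this proves the proposition.
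\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{thm_pencils}}\label{sec_proof}

We begin with the inequality in Theorem \ref{thm_pencils}. We prove it for all $a\ge 1$ and $e\ge 0$ by induction on $d$. A curve of genus $g\ge 2$ has no pencil of degree $1$, so pencils of degree $2$ have no base points. By Proposition \ref{pro_free} we may therefore assume that $d\ge 3$ and that some $\Lambda_b$ has a base point.

The base points form the zero set of a section of the rank $2$ bundle $\pi^*W^\vee\otimes L$ on the variety $\mathcal{X}$, which has dimension $\dim B+1$. Let $B'$ be an irreducible component of this zero set with its reduced structure. By Krull's height theorem,
\begin{align}\label{equ_krull}
\dim B'\ge\dim B-1.
\end{align}
The morphism $B'\to B$ is finite, since it is proper and a pencil has only finitely many base points.

The family $\mathcal{X}\times_BB'\to B'$ has a tautological section $\xi$. The pullback of $\pi^*W\to L$ vanishes along $\xi$, so it factors through $L(-\xi)$. This defines a family of marked pencils of degree $d-1$ over $B'$. Its member at a point $x\in B'$ above $b\in B$ is
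\[(\Lambda_b-x,\ E_b-x).\]
If this is isomorphic to a given marked pencil $(\Lambda,E)$ on a curve $X$, then
\begin{align}\label{equ_addpoint}
(\mathcal{X}_b,\Lambda_b,E_b)\cong(X,\Lambda+y,E+y),
\end{align}
where $y\in X$ is the image of $x$.

Assume first that $x$ lies in the support of $E_b-x$ for every $x\in B'$. Then the point $y$ in (\ref{equ_addpoint}) lies in the support of $E$, which is finite. By Lemma \ref{lem_redundancy} and the finiteness of $B'\to B$, the new family has redundancy at most $e$. Its marked members are supported on at most $a$ points. The induction hypothesis gives
\[\dim B'\le(d-1)+a-3+e.\]

Otherwise, $x$ lies outside the support of $E_b-x$ for all $x$ in a dense open subset of $B'$. On this subset $E_b-x$ is supported on at most $a-1$ points, and in particular $a\ge 2$. Since this condition on the support is closed, it holds on all of $B'$. As $y$ runs through $X$, the marked pencils $(\Lambda+y,E+y)$ form a closed curve in $\mathcal{P}_d(X)$. Hence Lemma \ref{lem_redundancy} and (\ref{equ_addpoint}) show that the new family has redundancy at most $e+1$. Now the induction hypothesis gives
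\[\dim B'\le(d-1)+(a-1)-3+(e+1).\]

In both cases $\dim B'\le d+a-4+e$. By (\ref{equ_krull}) we obtain $\dim B\le d+a-3+e$, which completes the induction.

To see that the bound is attained, let $X$ be a curve of genus $2$. For $d=2$ we take the canonical pencil, marked by a non-reduced member if $a=1$ and by a varying member if $a=2$. For $d\ge 3$ we consider the divisors
\[E=(d-a+1)x_1+x_2+\dots+x_a,\qquad (x_1,\dots,x_a)\in X^a.\]
By the Riemann--Roch theorem, $h^0(E)=d-1$ for all of them. Hence the pencils containing $E$ form a $\mathbb{P}^{d-3}$-bundle over $X^a$. Marking them by $E$ gives a family over a projective variety of dimension $d+a-3$. It has redundancy $0$, because $\operatorname{Aut}(X)$ is finite and $E$ determines $(x_1,\dots,x_a)$ up to finitely many choices. This proves Theorem \ref{thm_pencils}.

We turn to Theorem \ref{mainthm}. Fix a level $\ell\ge 3$ which is invertible in $k$. The moduli space of curves with level $\ell$ structure is quasi-projective, is finite and surjective over $M_g$, and carries a universal curve. Let $Z_1$ be a reduced irreducible component of the preimage of $Z$ which maps onto $Z$, and let $S$ be the total space of the universal curve over $Z_1$. Then $S$ is a projective variety of dimension $\dim Z+1$, and the fibers of $S\to Z$ have dimension $1$. The family $\mathcal{X}=S\times_{Z_1}S\to S$ has a section, namely the diagonal.

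For $1\le a\le d$ let $\mathcal{P}_{d,a}\subseteq\mathcal{P}_d(\mathcal{X}/S)$ be the closed subset where the marked member is supported on at most $a$ points. Suppose that the general fiber of $\mathcal{P}_{d,a}\to S$ is non-empty of dimension at least $t$. Then $\mathcal{P}_{d,a}$ has an irreducible component $B$ with
\[\dim B\ge\dim Z+1+t.\]
The points of $B$ in a given isomorphism class lie over a single fiber of $S\to Z$. There are finitely many of them above each point of $S$, since the automorphism group of a curve of genus $g\ge 2$ is finite. Thus the family over $B$ has redundancy at most $1$, and Theorem \ref{thm_pencils} gives
\begin{align}\label{equ_final}
\dim Z\le d+a-3-t.
\end{align}

If $\dim G^1_d(X)\ge\rho\ge 0$ for the general curve $X$ in $Z$, we may take $a=d$ and $t=\rho+1$ in (\ref{equ_final}). We obtain $\dim Z\le 2d-4-\rho$. The case $\rho=0$ is the bound for curves of gonality $d$. Finally, a rational function of degree $d$ with at most $a$ distinct poles defines a pencil marked by its polar divisor. Here we may assume $a\le d$, and (\ref{equ_final}) with $t=0$ gives $\dim Z\le d+a-3$. This proves Theorem \ref{mainthm}.

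\section{Proof of Corollary \ref{cor}}\label{sec_cor}

Let $X$ be a general curve in $Z$. In each case we find a lower bound for $\dim G^1_d(X)$ and apply Theorem \ref{mainthm}.

For (i) we use a theorem of Coppens and Martens \cite[Section 2]{CM91}: a curve of genus at least $4$ and Clifford index $c$ either has gonality $c+2$, or has gonality $c+3$ and infinitely many pencils of that degree. In the first case we can add an arbitrary base point to a pencil of degree $c+2$. So $\dim G^1_{c+3}(X)\ge 1$ in both cases, and
\[\dim Z\le 2(c+3)-4-1=2c+1.\]

For (ii) let $V\subseteq H^0(X,L)$ have dimension $r+1$, where $\deg L=\delta$. For a general effective divisor $A$ of degree $r-1$, the sections in $V$ which vanish on $A$ define a pencil of degree $\delta-r+1$ with line bundle $L(-A)$. Since $r-1\le g$, these line bundles fill a subset of $\operatorname{Pic}(X)$ of dimension $r-1$. Hence $\dim G^1_{\delta-r+1}(X)\ge r-1$, and
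\[\dim Z\le 2(\delta-r+1)-4-(r-1)=2\delta-3r-1.\]

For (iii) note that every line bundle of degree $g+1$ has at least two independent sections. Thus $\dim G^1_{g+1}(X)\ge g$, and we recover Diaz's bound
\[\dim Z\le 2(g+1)-4-g=g-2.\]
Now suppose that equality holds and fix $d$. By semicontinuity, $\dim G^1_d(X)$ is constant on a dense open subset of $Z$. If $G^1_d(X)$ is non-empty of dimension $\rho$ there, then Theorem \ref{mainthm} gives $g-2\le 2d-4-\rho$, that is, $\rho\le 2d-2-g$. This proves Corollary \ref{cor}.

\end{document}
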